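# A categorical Katz–Klemm–Vafa formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a projective K3 surface and $X=S\times\mathbb C$. We prove that, in every curve class, the Pandharipande–Thomas category of $X$ has a finite semiorthogonal decomposition into tensor products of quasi-BPS categories of $S$. This lifts the product form of the Katz–Klemm–Vafa formula to categories. The quasi-smooth stacks that define these Donaldson–Thomas categories need not have good moduli spaces. We handle this with a local-to-global principle that uses only a good moduli space for the semistable objects on the threefold.

## 1. Introduction

### 1.1. Motivation

Pădurariu and Toda [PT1] study quasi-BPS categories of symmetric quivers with potential as local models for categorical BPS invariants of Calabi–Yau threefolds. Numerical BPS invariants determine curve counts through product formulas. A basic test for the categorical invariants is whether these formulas lift to semiorthogonal decompositions. We prove that they do for local K3 surfaces.

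Let $S$ be a complex projective K3 surface and $X=S\times\mathbb C$. We write Chern characters on $S$ as $v=(r,\beta,n)$, and set
$$\langle v,v'\rangle=-\chi(v,v'),\qquad v^2=\beta^2-2r(r+n),\qquad \chi(v)=n+2r.$$
Let $R$ be the set of $v$ such that $\beta$ is effective and non-zero, $v$ is a multiple of a class of square at least $-2$, and
$$r\geq0,\ n>0\qquad\text{or}\qquad r<0,\ n\leq0. \tag{1.1}$$
By work of Toda [To2] and Maulik–Thomas [MT], the Euler characteristics of the moduli spaces of stable pairs satisfy
$$\sum_{\beta,n}e(P_n(X,\beta))\,y^\beta z^n=\prod_{v=(r,\beta,n)\in R}(1-y^\beta z^n)^{-|\chi(v)|\,e(S^{[v^2/2+1]})}. \tag{1.2}$$
This is the Euler characteristic version of the Katz–Klemm–Vafa formula [KKV]. The Gromov–Witten version was proved by Pandharipande–Thomas [PaT].

### 1.2. The categorical formula

The terms on both sides of (1.2) have categorical versions. Toda [To1] attached a dg-category $\mathcal{PT}_X(\beta,n)$ to $P_n(X,\beta)$. We use its idempotent complete version, obtained by gluing over charts (Subsection 2.1). Pădurariu–Toda [PT2] defined quasi-BPS categories
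$$\mathbb T^\sigma_S(v)_w\subset D^b(\mathfrak M^\sigma_S(v))_w,$$
where $\mathfrak M^\sigma_S(v)$ is the derived stack of semistable objects for a generic Bridgeland stability condition $\sigma$. Locally on the good moduli space, these are the preprojective quasi-BPS categories of [PT1].

**Theorem 1.1** (Subsection 6.2). *For every effective class $\beta$ and every $n\in\mathbb Z$, there is a finite semiorthogonal decomposition*
$$\mathcal{PT}_X(\beta,n)=\Big\langle\ \bigotimes_{i=1}^k\mathbb T^{\sigma_i}_S(v_i)_{m_i+v_i^2/2}\ \Big\rangle .$$
*There is one summand for each set $\{(v_i,m_i)\}_{i=1}^k$ of pairwise non-proportional elements of $R\times\mathbb Z$ with*
$$0\leq m_i<|\chi(v_i)|,\qquad \sum_i\beta_i=\beta,\qquad\sum_i n_i=n.$$
*Here $v_i=(r_i,\beta_i,n_i)$, and $\sigma_i$ is a stability condition generic for $v_i$.*

There is no restriction on the Picard rank of $S$ or on the divisibility of $\beta$. Grouping proportional pairs gives a product formula.

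**Corollary 1.2.** *In the Grothendieck ring of dg-categories,*
$$\sum_{\beta,n}[\mathcal{PT}_X(\beta,n)]\,y^\beta z^n=\prod_{(v,m)}\Big(1+\sum_{k\geq1}[\mathbb T_S(kv)_{km+k^2v^2/2}]\,y^{k\beta}z^{kn}\Big),$$
*where $(v,m)$ runs over the primitive elements of $R\times\mathbb Z$ with $0\leq m<|\chi(v)|$.*

We have dropped $\sigma$ here by the wall-crossing equivalence of [PT2]. The exponent $|\chi(v)|$ in (1.2) appears as the number of allowed weights.

### 1.3. Earlier work

When $\beta$ generates the Picard group, the numerical formula is due to Kawai–Yoshioka [KY], and Toda [To3] categorified it for the smooth moduli spaces of pairs on $S$. Only primitive classes $v$ occur in that case.

For general local surfaces, Pădurariu–Toda [PT3] proved a categorical DT/PT correspondence for reduced curve classes. They explain that in other classes the underlying quasi-smooth stack cannot in general be chosen to have a good moduli space. They suggest working over the good moduli space on the threefold, but the local structure of the categories over that space was not available. Section 3 supplies it. Related window theorems are in [To4, BPT].

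### 1.4. Outline of the proof

We follow a perturbation of the path of stability conditions used in the numerical argument of [To2]. It ends in a chamber where only line bundles on $S\times\mathbb P^1$ are stable.

Objects of both positive and negative rank on $S$ appear along the path, so the stack of pairs defining $\mathcal{PT}_X(\beta,n)$ is too small. Proposition 5.1 replaces it by larger stacks without changing the category.

At each wall we prove a categorical wall-crossing formula (Theorem 6.1). Its local form is in Section 4. That section uses the methods of Špenko–Van den Bergh [SV] and Halpern-Leistner–Sam [HLS], and is modelled on the framed decompositions of [PT1, PT4].

### 1.5. Notations

Tensor products of small dg-categories are idempotent completed. In $\langle\mathbb A,\mathbb B\rangle$ we have $\operatorname{Hom}(\mathbb B,\mathbb A)=0$. For a virtual representation $M$ and a cocharacter $\lambda$, we write $M^\lambda$, $M^{\lambda>0}$, $M^{\lambda<0}$ for the parts of zero, positive and negative weight. In formulas involving weights, a representation stands for the sum of its weights. The stacks of graded and filtered points [HL2] are denoted by $\operatorname{Grad}$ and $\operatorname{Filt}$.

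## 2. Preliminaries

### 2.1. DT categories

Let $\mathfrak M$ be a quasi-smooth derived stack, locally of finite type and with affine diagonal. Let $\operatorname{Sing}\mathfrak M$ be the classical truncation of its $(-1)$-shifted cotangent stack. For a conical open substack $\mathcal N\subset\operatorname{Sing}\mathfrak M$ of finite type, with complement $\mathcal N^c$, set
$$\mathcal D(\mathcal N)=\operatorname{IndCoh}(\mathfrak M)/\operatorname{IndCoh}_{\mathcal N^c}(\mathfrak M).$$
The subscript denotes singular support [AG]. Let $\mathcal{DT}(\mathcal N)$ be the subcategory of compact objects. Neither category changes if we replace $\mathfrak M$ by a finite type open substack containing the image of $\mathcal N$, and we do so freely.

A *Koszul chart* is a smooth affine morphism $\mathfrak U=s^{-1}(0)/G\to\mathfrak M$. Here $G$ is reductive, and $s$ is an equivariant map from a smooth affine variety $A_0$ to a representation $\mathcal E$. Put $Y=A_0\times\mathcal E^\vee$ and $f=\langle s,-\rangle$. Then $\operatorname{Crit}(f)/G$ is the pull-back of $\operatorname{Sing}\mathfrak M$. The Koszul equivalence identifies $\operatorname{IndCoh}(\mathfrak U)$ with graded quasi-coherent factorizations of $f$ on $Y/G$, and singular support with support [To1, §2.3].

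The category $\mathcal D(\mathcal N)$ is the limit of the corresponding categories on charts [AG, §8]. On finite type stacks with affine stabilizers, $D^b$ compactly generates $\operatorname{IndCoh}$, global sections are continuous, and $\operatorname{IndCoh}$ takes products to tensor products [DG]. We use the following consequences.

- The images of objects of $D^b(\mathfrak M)$ are compact generators of $\mathcal D(\mathcal N)$. They also generate on every chart, since charts are affine morphisms.
- An object is compact if it is compact on every chart.
- The categories $\mathcal D$ take products to tensor products.

In particular, $\mathcal{DT}(\mathcal N)$ is split-generated by the image of the singular support quotient of $D^b(\mathfrak M)$ from [To1].

### 2.2. Ext sheaves

For $A\in D^b(\mathfrak M)$ and $F\in\mathcal D(\mathcal N)$, the local Ext groups form a graded quasi-coherent sheaf $\mathcal Ext^*(A,F)$ on $\mathcal N$. On a chart it is the cohomology of the complex $A^\vee\otimes F$. The object $F$ vanishes if all these sheaves do.

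**Lemma 2.1.** *An object $F$ is compact if and only if $\mathcal Ext^*(A,F)$ is coherent for all $A\in D^b(\mathfrak M)$.*

*Proof.* Only the "if" direction needs proof. We work on an affine open subset of a chart and forget the grading. Choose $A$ whose support is all of $\operatorname{Crit}(f)$. The periodic complex $A^\vee\otimes F$ has coherent cohomology on a smooth variety, so it is perfect. Hence $A\otimes A^\vee\otimes F$ is compact.

By the Hopkins–Neeman theorem, the Koszul complex $K$ on the partial derivatives of $f$ lies in the thick subcategory generated by $A\otimes A^\vee$. Thus $K\otimes F$ is compact. The partial derivatives act null-homotopically, so $F$ is a summand of $K\otimes F$. ∎

### 2.3. Hall functors

Let $\mathfrak Z\subset\operatorname{Grad}\mathfrak M$ be open of finite type, and let $\mathfrak S\subset\operatorname{Filt}\mathfrak M$ be its preimage. We have maps
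$$\mathfrak Z\xleftarrow{\ q\ }\mathfrak S\xrightarrow{\ p\ }\mathfrak M,$$
with $q$ quasi-smooth and $p$ representable. We do not assume that $p$ is proper. Put $\mathcal Z=\operatorname{Sing}\mathfrak Z\cap\operatorname{Grad}\mathcal N$, and assume:

**(H)** $\mathcal Z$ is a union of components of $\operatorname{Grad}\mathcal N$, and every filtration of a point of $\mathcal N$ lying over $\mathfrak S$ has its associated graded in $\mathcal N$.

On a Koszul chart, the Hall functor of a cocharacter $\lambda$ corresponds, up to shift, to
$$B\longmapsto p_{\lambda*}q_\lambda^*\big(B\otimes\det(\mathcal E^{\lambda>0})^{-1}\big),\qquad Y^\lambda/G^\lambda\xleftarrow{q_\lambda}Y^{\lambda\geq0}/G^{\lambda\geq0}\xrightarrow{p_\lambda}Y/G. \tag{2.1}$$
See [PT1, §2.3] and [To1, §2.4].

Let $A\in D^b(\mathfrak M)$ and $B\in\operatorname{IndCoh}(\mathfrak Z)$. As $g$ runs over smooth maps from affine schemes to $\mathfrak S$, the groups $\operatorname{Hom}^*(A,p_*g_*g^*q^*B)$ form a quasi-coherent sheaf $\mathcal H(A,B)$ on $\mathfrak S\times_{\mathfrak M}\operatorname{Sing}\mathfrak M$. There is a spectral sequence from its higher direct images to $\mathcal Ext^*(A,p_*q^*B)$.

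The attracting stacks of Koszul charts form a smooth cover of $\mathfrak S$. On these, the description (2.1) identifies $\mathcal H(A,B)$, up to shift, with
$$\mathcal Ext^*_{Y^{\lambda\geq0}}\big(p_\lambda^*A,\ q_\lambda^*B\otimes\det(\mathcal E^{\lambda>0})^{-1}\big). \tag{2.2}$$
The partial derivatives of $f$ annihilate (2.2), so $\mathcal H(A,B)$ is a sheaf on $\operatorname{Filt}(\operatorname{Sing}\mathfrak M)$. By (H), it vanishes over $\mathcal N$ if the singular support of $B$ avoids $\mathcal Z$. Hence $p_*q^*$ descends to a continuous functor
$$\Phi\colon\mathcal D(\mathcal Z)\to\mathcal D(\mathcal N).$$

## 3. Slices for DT categories

In this section $\mathcal N$ has a separated good moduli space $\pi\colon\mathcal N\to N$. We make no such assumption on $\mathfrak M$, whose stabilizers may be non-reductive.

### 3.1. Construction of slices

Let $z\in\mathcal N$ be a closed point with image $x\in\mathfrak M$. Its stabilizer $G$ is a reductive subgroup of $\operatorname{Aut}(x)$. By [AHR, Theorem 1.2], there is a smooth affine morphism from the quotient of an affine $G$-scheme to the truncation of $\mathfrak M$, sending a fixed point to $x$. This quotient is cohomologically affine, so it lifts to a stack smooth over $\mathfrak M$. Near the fixed point the lift is a Koszul chart (cf. [HL3, §4.2]). We choose the presentation to be minimal, so $\mathcal E=H^1(\mathcal T)$, where $\mathcal T$ is the tangent complex of $\mathfrak M$ at $x$.

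The point $z$ lifts to a fixed point of $\operatorname{Crit}(f)$. Let $T$ be the relative tangent space of the smooth map $\operatorname{Crit}(f)/G\to\operatorname{Sing}\mathfrak M$ at this point. The map preserves the stabilizer of $z$, so $T$ embeds in $T_zY$. Choose an equivariant map $\tau\colon Y\to T$ that vanishes at $z$ and whose differential is the identity on $T$.

Let $Y'$ be a small saturated affine neighbourhood of $z$ in $\tau^{-1}(0)$. It is smooth, and
$$e\colon\mathcal N'=(\operatorname{Crit}(f)\cap Y')/G\longrightarrow\mathcal N$$
is étale and affine. By Luna's fundamental lemma we may shrink $Y'$ so that $e$ is the base change of an étale map $N'\to N$. We may also assume that $Y'/G$ is the base change of $V/G$ along an étale map to $V/\!\!/G$, where $V=T_zY'$. We call $Y'/G$ a *slice*. Finitely many slices cover $\mathcal N$. Comparing tangent complexes gives
$$V-\mathfrak g=\mathcal T+\mathcal E+\mathcal E^\vee \tag{3.1}$$
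in the representation ring of $G$.

Let $\mathcal D'$ be the category of ungraded quasi-coherent factorizations of $f$ on $Y'/G$. Restriction defines a functor $e^*\colon\mathcal D(\mathcal N)\to\mathcal D'$. It is a composite of pull-backs along affine morphisms. Therefore its image generates, and it has a continuous right adjoint $e_*$. We have
$$\mathcal Ext^*(e^*A,e^*F)=e^*\mathcal Ext^*(A,F),\qquad \mathcal Ext^*(A,e_*B)=e_*\mathcal Ext^*(e^*A,B), \tag{3.2}$$
where we pass to periodic categories in the second formula. The first holds because, before restriction to $Y'$, the Ext sheaf is a smooth pull-back from $\operatorname{Sing}\mathfrak M$, and $\tau$ is a relatively regular sequence. The second is adjunction on charts.

By (3.2) and Lemma 2.1, *vanishing and compactness can be checked on slices*. Also, every object of $\mathcal D'$ is supported on $\mathcal N'$.

### 3.2. Compatibility with Hall functors

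Assume (H). Graded and filtered points commute with base change on the good moduli space [HL2], so
$$\operatorname{Grad}\mathcal N'=\operatorname{Grad}\mathcal N\times_NN',\qquad\operatorname{Filt}\mathcal N'=\operatorname{Filt}\mathcal N\times_NN'. \tag{3.3}$$
Thus the stacks $Y'^\lambda/G^\lambda$ lying over $\mathcal Z$ serve as slices for $\mathcal Z$. We again write $e^*$ for restriction to their disjoint union. Formula (3.2) holds for it by the same argument. Let $\Phi'$ be the sum of the functors (2.1) for $Y'$.

**Proposition 3.1.** *There is a natural isomorphism $e^*\Phi\cong\Phi'e^*$.*

*Proof.* The attracting stacks of $\mathfrak U$ embed in $\mathfrak S\times_{\mathfrak M}\mathfrak U$, and both are smooth over $\mathfrak S$. Restrict along this embedding, apply (2.1), and then restrict from $Y^{\lambda\geq0}$ to $Y'^{\lambda\geq0}$. This gives a map $e^*\Phi B\to\Phi'e^*B$.

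It suffices to show that this map becomes an isomorphism after applying $\mathcal Hom(e^*A,-)$ for $A\in D^b(\mathfrak M)$. Both restrictions are local on $\mathfrak S\times_{\mathfrak M}\mathfrak U$. So the resulting map is the direct image of a map of complexes on that stack, and we compare their cohomology sheaves.

Before we impose $\tau=0$, the cohomology of the source is the pull-back of $\mathcal H=\mathcal H(A,B)$ along a base change of $\operatorname{Crit}(f)/G\to\operatorname{Sing}\mathfrak M$. Since $\tau$ is relatively regular, after restriction it is the pull-back of $\mathcal H$ to $\operatorname{Filt}\mathcal N\times_{\mathcal N}\mathcal N'$.

For the target we start from (2.2), which is the pull-back of $\mathcal H$ along the smooth map $\operatorname{Filt}(\operatorname{Crit}(f)/G)\to\operatorname{Filt}(\operatorname{Sing}\mathfrak M)$. This map has relative dimension $\dim T^{\lambda\geq0}$. The subvariety $Y'^{\lambda\geq0}$ is cut out by the same number of equations. By (3.3), these equations cut out a stack étale over $\operatorname{Filt}\mathcal N$, so they are relatively regular. Thus the cohomology of the target is the pull-back of $\mathcal H$ to $\operatorname{Filt}\mathcal N'$.

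The two stacks agree by (3.3). Our map is linear over functions and is the identity on sections pulled back from $\mathcal H$. It is therefore an isomorphism. ∎

The maps $p_\lambda$ are proper, so $\Phi'$ preserves compact objects. Hence so does $\Phi$, and its right adjoint $\Phi^R$ is continuous.

### 3.3. Compatibility with adjoints

**Proposition 3.2.** *(i) The natural map $e^*\Phi^R\to\Phi'^Re^*$ is an isomorphism.*

*(ii) Let $\mathcal W\subset\mathcal D(\mathcal N)$ be the common kernel of a family of weight components of functors $\Phi^R$, and let $\mathcal W'\subset\mathcal D'$ be the corresponding kernels on slices. Suppose that all these subcategories are generated by objects compact in the ambient category. Then the right adjoint of $\mathcal W\hookrightarrow\mathcal D(\mathcal N)$ commutes with restriction to slices.*

*Proof.* Let $K\supset\mathbb C$ be algebraically closed of transcendence degree at least $\dim N$. Extend scalars to $K[t^{\pm1}]$, where $t$ has degree $2$. This operation is conservative and commutes with continuous adjoints. It makes all categories periodic.

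We first prove an excision statement. Let $y'$ be a closed point of $N'_K$, with image $y$. Shrink $N'_K$ so that $y'$ is the only preimage of $y$. If $B$ is supported over $y'$, then (3.2) shows that $e_*B$ is supported over $y$ and that $e^*e_*B\cong B$.

By (3.2) and étale excision for quasi-coherent sheaves, the unit $F\to e_*e^*F$ induces an isomorphism on local cohomology along $\pi^{-1}(y)$ in every chart. Taking the limit over charts gives
$$\operatorname{Hom}(C,F)=\operatorname{Hom}(e^*C,e^*F)\quad\text{whenever $C$ is supported over $y$.} \tag{3.4}$$
The same statements hold for $\mathcal Z$.

Now let $B$ be an object on the slices of $\mathcal Z$ that is supported over $y'$. By Proposition 3.1, $\Phi e_*B$ is supported over $y$ and restricts to $\Phi'B$. Applying (3.4) twice, we obtain
$$\begin{aligned}\operatorname{Hom}(B,e^*\Phi^RF)&=\operatorname{Hom}(e_*B,\Phi^RF)=\operatorname{Hom}(\Phi e_*B,F)\\&=\operatorname{Hom}(\Phi'B,e^*F)=\operatorname{Hom}(B,\Phi'^Re^*F).\end{aligned}$$
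Let $D$ be the cone of the map in (i). Take $B$ to be a compact generator $A'$ tensored with the Koszul complex of $y'$. We find that the complex of $\mathcal O(Y')^G$-modules $\operatorname{Hom}(A',D)$ has zero fibre at every $K$-point of $N'$. This complex is supported on $N'$, and every point of $N'$ is the image of a $K$-point. Hence $D=0$.

For (ii), use the same argument with $\Phi$ replaced by the inclusion. The only additional fact needed is that $e_*B\in\mathcal W$ when $B\in\mathcal W'$ is supported over $y'$, and this follows from (i). ∎

## 4. Windows for framed symmetric quivers

### 4.1. Polytopes and categories

Let $G=\prod_iGL(V_i)$. Fix positive integers $j_i$ and an integer $\kappa\geq0$. Consider a representation
$$V=V_0\oplus U,\qquad U=\bigoplus_iV_i^{\oplus\kappa j_i},$$
where $V_0$ is a self-dual sum of copies of $\mathbb C$, $V_i$, $V_i^\vee$ and $\operatorname{Hom}(V_i,V_{i'})$. It is the representation space of a quiver with a framing vertex. Let $V^+$ be the locus of representations generated by the framing vertex. Let $V^-$ be the locus of those whose duals are so generated.

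Let $\epsilon_\alpha$ be the standard weights, and put $j_\alpha=j_i$ if $\epsilon_\alpha$ is a weight of $V_i$. For a set $I$ of indices, let $1_I$ be its indicator cocharacter, and put
$$j(I)=\sum_{\alpha\in I}j_\alpha,\qquad \mathbf j_I=\sum_{\alpha\in I}j_\alpha\epsilon_\alpha,\qquad \Box_I[a,b]=\Big\{\sum_{\alpha\in I}j_\alpha x_\alpha\epsilon_\alpha:\ a\leq x_\alpha\leq b\Big\}.$$
We omit $I$ when it contains all indices. The norm $|\lambda|^2=\sum j_\alpha\lambda_\alpha^2$ identifies a rational cocharacter $\lambda$ with a weight $\lambda^\flat$.

Let $\mathbf W=\frac12\sum_\gamma[0,\gamma]$, summed over the weights $\gamma$ of $V_0$. Let $\rho$ be half the sum of the positive roots, and let $\delta$ be half of a character of $G$. For rational $a\leq b\leq a+\kappa$, let $\Xi[a,b]$ be the set of dominant weights $\nu$ with
$$y(\nu):=\nu+\rho-\delta\in\mathbf W+\Box[a,b].$$
For a set $\Xi$ of dominant weights, let $\langle\Xi\rangle\subset D^b(V/G)$ be generated by the bundles $\Gamma_G(\nu)\otimes\mathcal O$ with $\nu\in\Xi$. Put $\mathbb M[a,b]=\langle\Xi[a,b]\rangle$. We write $b-0$ for a number slightly smaller than $b$.

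For dominant $\lambda$, the generators of $\mathbb M[a,b]$ have $\lambda$-weights at most
$$m_\lambda[a,b]=\big\langle\lambda,\delta+\tfrac12(V_0-\mathfrak g)^{\lambda>0}\big\rangle+\sum_\alpha j_\alpha\max(a\lambda_\alpha,b\lambda_\alpha).$$

### 4.2. Semiorthogonal decompositions

Put $\Psi_\lambda=p_{\lambda*}(\omega_{p_\lambda}\otimes q_\lambda^*-)$, with right adjoint $R_\lambda=q_{\lambda*}p_\lambda^*$. The weights of $R_\lambda(\Gamma_G(\nu)\otimes\mathcal O)$ are at most $\langle\lambda,\nu\rangle$, and the top weight part is $\Gamma_{G^\lambda}(\nu)\otimes\mathcal O$.

By the Koszul resolution and the Borel–Weil–Bott theorem, the cone of the counit
$$\Psi_\lambda(\Gamma_{G^\lambda}(\nu)\otimes\mathcal O)\longrightarrow\Gamma_G(\nu)\otimes\mathcal O \tag{4.1}$$
is generated by the bundles with highest weights $(\nu+\gamma_J)^+$. Here $\gamma_J$ is the sum of a non-empty multiset $J$ of weights of $V^{\lambda<0}$. The superscript $+$ denotes the dominant $\rho$-shifted Weyl conjugate, and the term is omitted if there is none.

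**Lemma 4.1.** *Let $\Xi=\Xi_0\sqcup\bigsqcup_\lambda\Xi_\lambda$ be finite. Suppose that $\langle\lambda,\nu\rangle\leq m_\lambda$ on $\Xi$, with equality exactly on $\Xi_\lambda$. Suppose also that $(\nu+\gamma_J)^+\in\Xi_0$ for $\nu\in\Xi_\lambda$ and all $J$ as above. Then $\Psi_\lambda$ is fully faithful on $\langle\Xi_\lambda\rangle\subset D^b(V^\lambda/G^\lambda)$, and*
$$\langle\Xi\rangle=\Big\langle\langle\Xi_0\rangle,\ \bigoplus_\lambda\Psi_\lambda\langle\Xi_\lambda\rangle\Big\rangle.$$
*The decomposition triangle of $F$ is given by the counit $\bigoplus_\lambda\Psi_\lambda(R_\lambda F)_{m_\lambda}\to F$.*

*Proof.* The functor $(R_\lambda-)_{m_\lambda}$ kills the generators outside $\Xi_\lambda$, and the cone of (4.1) lies in $\langle\Xi_0\rangle$. This proves all the assertions on generators. ∎

**Proposition 4.2.** *(i) For $t>0$, let $\Xi$ (resp. $\Xi_0$) consist of the $\nu$ such that the distance from $y(\nu)$ to $\mathbf W+\Box[a,a+\kappa]$ is at most $t$ (resp. less than $t$). Then Lemma 4.1 applies, with $|\lambda|=t$ and $m_\lambda=m_\lambda[a,a+\kappa]+t^2$.*

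*(ii) For $a<b\leq a+\kappa$, one passes from $\Xi[a,b-0]$ to $\Xi[a,b]$ by steps $j=1,2,\dots$ to which Lemma 4.1 applies. Step $j$ uses the dominant $\lambda=1_I$ with $j(I)=j$, and $m_\lambda=m_\lambda[a,b]$. The set $\Xi_\lambda$ consists of all $G^\lambda$-dominant $\nu$ with*
$$\nu+\rho_{G^\lambda}-\delta-\tfrac12(V_0-\mathfrak g)^{\lambda>0}\in\mathbf W^\lambda+b\,\mathbf j_I+\Box_{I^c}[a,b-0], \tag{4.2}$$
*where $\mathbf W^\lambda$ is the polytope of $V_0^\lambda$.*

*Proof.* Since $V_0$ is self-dual, $\mathbf W$ is the sum of the segments $[-\gamma/2,\gamma/2]$ over pairs $\pm\gamma$. Hence a point of the face maximizing $\lambda$ stays in $\mathbf W$ when we add any multiset of weights of $V_0^{\lambda<0}$.

(i) Write $y(\nu)=z+\lambda^\flat$, where $z$ is the nearest point of the polytope. Then $\lambda$ is rational and dominant, and $z$ lies on the face maximizing $\lambda$. This gives the inequalities and their equality cases.

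The point $z+\gamma_J$ lies in the polytope. For the weights of $V_0$ we have just seen this. For those of $U$, the box coordinate is $a$ whenever $\lambda_\alpha<0$, and we increase it by at most $\kappa$. Since $z+\gamma_J$ is not on the face, it is not the point nearest to $y(\nu)+\gamma_J$. So the distance strictly decreases.

(ii) Call $I$ *tight* for $y\in\mathbf W+\Box[a,b]$ if $y$ maximizes $1_I$. All non-zero weights have the form $\pm\epsilon_\alpha$ or $\epsilon_\alpha-\epsilon_{\alpha'}$. The support function of the polytope is therefore linear on each cone given by an ordering of the $\lambda_\alpha$ and $0$. It follows that if $y$ maximizes $\lambda$, then $\{\alpha:\lambda_\alpha\geq c\}$ is tight for all $c>0$. In particular, unions of tight sets are tight. Let $I(y)$ be the largest tight set.

Consider the expressions $y=z+x$ with $z\in\mathbf W$ and $x\in\Box[a,b]$. If $\alpha\in I(y)$, then $x_\alpha=b$ in all of them. Conversely, if $x_\alpha=b$ in all of them, linear programming duality gives a $\lambda$ maximized by $y$ with $\lambda_\alpha>0$, so $\alpha\in I(y)$. By averaging, we may choose an expression with $x_\alpha<b$ for all $\alpha\notin I(y)$.

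Filter $\Xi[a,b]$ by $j(I(y(\nu)))$. The zeroth term is $\Xi[a,b-0]$. For $I=I(y(\nu))$, the cocharacter $\lambda=1_I$ is dominant and $V^{\lambda<0}\subset V_0$. Then $y+\gamma_J=(z+\gamma_J)+x$ lies in the polytope, and its largest tight set is strictly contained in $I$. Thus Lemma 4.1 applies.

Finally, (4.2) says that $I(y(\nu))=I$. In this case no other Weyl translate of $I$ is tight. So $y(\nu)$ is positive on the coroots of $\mathfrak g^{\lambda>0}$, and $G^\lambda$-dominance implies $G$-dominance. ∎

Every object of $D^b(V/G)$ lies in one of the categories in (i). Hence the proposition gives
$$\mathbb M[a,b]=\{F:\ (R_\lambda F)_m=0\text{ for all }\lambda\text{ and all }m>m_\lambda[a,b]\}. \tag{4.3}$$

### 4.3. The two chambers

**Proposition 4.3.** *Suppose that $2a\,j(I)\notin\mathbb Z$ for all non-empty $I$. Then restriction gives equivalences*
$$\mathbb M[a,a+\kappa]\simeq D^b(V^+/G),\qquad\mathbb M[a,a]\simeq D^b(V^-/G).$$

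*Proof.* The Kempf–Ness cocharacters are the $-1_I$ for $V^+$ and the $1_I$ for $V^-$. In each case, the $\lambda$-weights of the generators lie in an interval of length $-\langle\lambda,(V-\mathfrak g)^{\lambda<0}\rangle$ with non-integral endpoints. The window theorem [HL1, Theorem 2.10] gives full faithfulness.

For generation, first suppose $U=0$. Starting from a large box, shrink it to a point from above and from below as in Proposition 4.2(ii). At each step the complexes $\Psi_\lambda(\Gamma_{G^\lambda}(\nu)\otimes\mathcal O)$ and $p_{-\lambda*}q_{-\lambda}^*(\Gamma_{G^\lambda}(\nu)\otimes\mathcal O)$ are built from $\nu$ and the same weights $(\nu+\gamma_J)^+$, by self-duality. One of the two is supported on the unstable locus. So the generator $\nu$ can be discarded on $V^\pm$.

In general, apply this argument to $V\oplus U^\vee$ and to $V_0$. The polytope of $V\oplus U^\vee$ is $\mathbf W+\Box[-\kappa/2,\kappa/2]$. We conclude using $(V\oplus U^\vee)^+=V^+\times U^\vee$ and $V^-=V_0^-\times U$. ∎

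These decompositions and equivalences are linear over $V/\!\!/G$. They therefore persist after étale base change on $V/\!\!/G$, and after passing to factorizations of an invariant function (see [PT5, §2.6]). Formula (4.3) expresses semiorthogonality, so it persists as well, including for ind-completions.

## 5. Framed objects on $S\times\mathbb P^1$

### 5.1. Pairs and framed objects

Fix an ample divisor $H$, and put $d(v)=H\cdot\beta$. Let $\mathcal A\subset D^b(S)$ be the tilted heart generated by torsion sheaves, slope stable sheaves of positive slope, and the shifts by $[1]$ of slope stable sheaves of slope at most zero. It is noetherian, membership in it is open in families [Br, To5], and $o=\mathcal O_S[1]$ is a simple object.

Let $\mathfrak P(u)$ be the derived stack of pairs $\mathcal O_S\to F$ with $F\in\mathcal A$ of class $u$. Equivalently, it parametrizes exact sequences
$$0\to F\xrightarrow{\ \iota\ }F'\to o\to0.$$
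Its tangent complex is $R\operatorname{Hom}(F',F)[1]$, so it is quasi-smooth. By Serre duality, a point of $\operatorname{Sing}\mathfrak P(u)$ is such a sequence together with a second map $\phi\colon F\to F'$.

Let $\operatorname{pr}\colon S\times\mathbb P^1\to S$ be the projection. The Abramovich–Polishchuk heart [AP]
$$\mathcal A_{\mathbb P^1}=\{E:\operatorname{pr}_*E(k)\in\mathcal A\text{ for }k\gg0\}$$
is noetherian. We say that $E\in\mathcal A_{\mathbb P^1}$ has *rank one* if its derived fibre $E_x$ is isomorphic to $o$ for general $x$. We say it is *torsion* if the general fibre vanishes. A *framing* is an isomorphism $E_\infty\cong o$. The *class* of $E$ is $\operatorname{ch}(\operatorname{pr}_*E(-1))$.

The Beilinson resolution
$$E=\operatorname{Cone}\big(x_0\phi-x_1\iota\colon F\boxtimes\mathcal O(-1)\to F'\boxtimes\mathcal O\big)$$
identifies $\operatorname{Sing}\mathfrak P(u)$ with the stack of framed objects of class $u$ such that $\operatorname{pr}_*E(-1)\in\mathcal A$. Scaling $\phi$ corresponds to scaling the coordinate on $\mathbb P^1$.

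The cone of a stable pair on $X$ is such an object. This embeds $P_n(X,\beta)$ as a conical open substack of $\operatorname{Sing}\mathfrak P(0,\beta,n)$, lying over the open locus where $F$ is a sheaf. It is the presentation used in [To1, Chapter 4], and
$$\mathcal{PT}_X(\beta,n)=\mathcal{DT}(P_n(X,\beta)).$$

### 5.2. Invariance under twisting

The operation $E\mapsto E(1)$ is an open embedding $\operatorname{Sing}\mathfrak P(u)\hookrightarrow\operatorname{Sing}\mathfrak P(u+[o])$. The next result is a form of linear Koszul duality (cf. [MR]).

**Proposition 5.1.** *For a conical open $\mathcal N\subset\operatorname{Sing}\mathfrak P(u)$ of finite type, there is an equivalence $\mathcal{DT}(\mathcal N)\simeq\mathcal{DT}(\mathcal N(1))$.*

*Proof.* Put $u'=u+[o]$. On the stack $\mathfrak M(u')$ of objects $F'\in\mathcal A$, the complex $\mathcal V=R\Gamma(F')$ has amplitude $[-1,1]$, and its total space is $\mathfrak P(u')$. Since $o$ is simple, a point of $\mathfrak P(u)$ is a non-zero map $F'\to o$. So $\mathfrak P(u)$ is the complement of the zero section in $\mathcal V^\vee[-1]$.

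Let $\mathfrak T$ parametrize a point $(F',\xi)$ of $\mathfrak P(u')$, a line $L$, a non-zero map $c_1\colon F'\to o\otimes L$, and a null-homotopy of the Serre pairing $\langle c_1,\xi\rangle$. Let $p\colon\mathfrak T\to\mathfrak P(u')$ be the projection, and let $q\colon\mathfrak T\to\mathfrak P(u)$ record $(F'\otimes L^{-1},c_1)$. We show that $p_*q^*$ induces the equivalence.

All three stacks lie over the rigidification of $\mathfrak M(u')$ by scalars. So we may work over a Koszul chart $s^{-1}(0)\subset A_0$ of the rigidification, with trivial group. Represent $\mathcal V$ by maps $V^{-1}\xrightarrow{\partial}V^0\xrightarrow{\partial}V^1$ on $A_0$ and a homotopy $h\colon V^{-1}\otimes\mathcal E\to V^1$ with $\partial^2=h(-,s)$. The factorization model of $\mathfrak P(u')$ is
$$\mathcal Y=\{(x,\xi,\psi,c)\in A_0\times V^0\times\mathcal E^\vee\times(V^1)^\vee\}/(V^{-1}\rtimes\mathbb C^*),\qquad f=\langle\psi,s\rangle+\langle c,\partial\xi\rangle.$$
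Here $\eta\in V^{-1}$ translates $(\xi,\psi)$ by $(\partial\eta,-\langle c,h(\eta,-)\rangle)$.

Near the points of $\mathfrak P(u)$ these translations are free, because $\mathfrak P(u)$ is quasi-smooth. There $\mathfrak P(u)$ is the zero locus of $(\partial^*c,s)$, viewed as a section of the dual of $(V^0\oplus\mathcal E^\vee)/V^{-1}$. Its factorization model is thus a neighbourhood of $\operatorname{Crit}(f)\cap\{c\neq0\}$ in the same $\mathcal Y$, with the same function.

Likewise, $\mathfrak T$ is the zero locus of $(\partial^*c_1,s,\partial\xi)$. The dual fibre coordinates are $(\xi_1,\psi,c)$, modulo $V^{-1}$ and the line spanned by $(\xi,0,-c_1)$. We use the functoriality of the Koszul equivalence [To1, §2.4]. Up to a line bundle and a shift, $q^*$ is pull-back followed by push-forward from the subbundle $c=0$. The functor $p_*$ is pull-back along $(\psi,c)\mapsto(0,\psi,c)$ followed by push-forward.

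These two bundle maps are transverse. Their fibre product is given by $c=tc_1$ and $\xi_1=t\xi$, for a scalar $t$. By base change, $p_*q^*$ is given by the correspondence
$$(x,t\xi,\psi,c_1)\longleftarrow(x,c_1,\xi,\psi,t)\longrightarrow(x,\xi,\psi,tc_1).$$
Over $c\neq0$ we may rescale $L$ so that $t=1$, and both maps become the identity. Hence $p_*q^*$ induces an equivalence from $\operatorname{IndCoh}(\mathfrak P(u))$ to the quotient category of the open set $c\neq0$, compatibly with supports.

It remains to identify the map on points. The stack $\mathfrak T$ parametrizes flags $F\subset F'\subset F''$ with $F''/F\cong o\otimes W$, where $W$ is an extension of $\mathbb C$ by $L$. Its dual obstruction space is $\operatorname{Hom}(F,F'')$. On critical loci, the correspondence says that $\phi$ and $\phi'$ have the same image in this space, that is, $\iota'\phi=\phi'\iota$. This is the relation between the Beilinson resolutions of $E$ and $E(1)$. ∎

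### 5.3. Stability

For a real divisor $D$ and a real number $c$, put $\theta(r,\beta,n)=-n+D\cdot\beta+cr$. Let $D_\perp$ be the component of $D$ orthogonal to $H$. On the convex open set $2c+D_\perp^2>0$, the pair $\sigma_\theta=(\theta+id,\mathcal A)$ is a stability condition [Br]. Conditions on Harder–Narasimhan phases are open in families, and semistable objects of fixed class and phase are bounded [To5].

Call a rank one object $E$ *$\theta$-semistable* if every fibre $E_x$ has its phases in $[\frac12,\frac32]$. Call it *$\theta$-stable* if they lie in the open interval. This fibrewise viewpoint follows Nesterov's description of stable pairs as quasimaps [Ne]. Both conditions are open in families, since $\mathbb P^1$ is proper.

The objects $H^{-1}_{\mathcal A}(E_x)$ and $H^0_{\mathcal A}(E_x)$ are the largest subobject and quotient of $E$ killed by the maximal ideal of $x$. So semistability means that $\theta\geq0$ on torsion subobjects and $\theta\leq0$ on torsion quotients. Since $o$ is simple, every subobject of $E$ is torsion or has torsion quotient. Thus this is semistability in the sense of King for the additive function
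$$E'\longmapsto\theta(E')-\operatorname{rk}(E')\,\theta(E). \tag{5.1}$$

Fix $\beta\neq0$ and $n$. Put $d_0=H\cdot\beta$ and $\mu=1/(4d_0)$. We consider only objects with $d(E)\leq d_0$. A *wall* is a hyperplane $\theta(v)=0$ with $0<d(v)\leq d_0$ and $v^2\geq-2$. The walls are locally finite, because the kernel of the central charge is negative definite.

A semistable $E$ has a filtration whose factors are a stable rank one object and at most $d_0$ objects $i_{x*}Q$. Here each $Q$ is $\sigma_\theta$-stable with $\theta(Q)=0$. For fixed $E$, stability is open in $\theta$ and semistability is closed. Hence both are constant on chambers.

Consider the ray
$$\theta_c=-n+\mu d+c(r+\mu d),\qquad c>0.$$
It meets the wall of $v$ exactly when $(n-\mu d)(r+\mu d)>0$, which is condition (1.1). Such a class lies in $R$, since the inequalities $\beta^2\geq-2$ and $d>0$ make its curve class effective. Beyond the wall, $\theta_c(v)$ has the sign of $r+\mu d$, which is also the sign of $\chi(v)$.

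**Proposition 5.2.** *(i) For $0<c\ll1$, the $\theta_c$-semistable objects are the $o\boxtimes\mathcal O(k)$.*

*(ii) For every $\theta$, the semistable objects form a bounded family up to twisting.*

*(iii) For $c\gg0$, the framed $\theta_c$-semistable objects of class $(0,\beta,n)$ are the cones of stable pairs on $X$.*

*Proof.* (i) The stable factors of $E_x$ have $\theta_c\leq0$, and these values add up to $\theta_c(o)=-c$. A factor of class $(r,\beta',n')$ therefore satisfies $-c\leq\theta_c\leq0$, as well as $|d|\leq d_0$. Its square is at least $-2$, so the Hodge index theorem gives
$$r(r+n')\leq M:=d_0^2/(2H^2)+1. \tag{5.2}$$
For small $c$ we have $|n'-cr|<1/2$. If $n'\neq0$, then $r$ has the sign of $n'$ and $|r|>1/(2c)$, which contradicts (5.2). So $n'=0$ and $r^2\leq M$. Then $\mu|d|\leq c(\sqrt M+2)$, which forces $d=0$.

The factor thus has $\theta_c=cr<0$, so $r=-1$ and it is the only factor. Hence $E_x\cong o$ for all $x$, which proves (i). The same estimate shows that $\theta_c$ lies on no wall.

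(ii) Join $\theta$ to the chamber of (i) by a segment, and induct over the finitely many walls it meets. An object semistable on a wall is an iterated extension of an object stable in the preceding chamber and boundedly many objects $i_{x*}Q$ from bounded families. Objects semistable in the next chamber are semistable on the wall.

(iii) The induction in (ii) shows that if a strictly $\theta_c$-semistable object of class $(0,\beta,n)$ exists, then $(\beta,n)=\sum(\beta_i,n_i)$ for some $v_i\in R$, one of which has $\theta_c(v_i)=0$. There are finitely many such decompositions. Indeed, (5.2) bounds the terms with $r_i\neq0$, and the other terms have $n_i>0$. So for $c\gg0$ semistability is independent of $c$ and agrees with stability.

Let $Q\in\mathcal A$ have $d(Q)\leq d_0$. We claim:

- The phases of $Q$ are less than $\frac12$ for all $c\gg0$ if and only if $Q$ is a sheaf without zero-dimensional subsheaves.
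- They are greater than $\frac12$ for all $c\gg0$ if and only if $H^0(Q)$ is zero-dimensional.

For necessity, evaluate $\theta_c$ on $H^{-1}(Q)[1]$, on zero-dimensional subsheaves, and on $H^0(Q)$. For sufficiency, write $\theta_c=\theta_1+(c-1)(r+\mu d)$. By the Harder–Narasimhan property, $\theta_1$ is bounded below on subobjects of $Q$ and above on quotients. In the first case, non-zero subobjects have $r+\mu d\geq\mu$. In the second, quotients are zero-dimensional or have $r+\mu d\leq-3/4$. This proves the claim.

Put $I=E[-1]$. By the claim, $E$ is stable for $c\gg0$ exactly when every $I_x$ lies in degrees $0$ and $1$, with $H^1(I_x)$ zero-dimensional and $H^0(I_x)$ free of zero-dimensional subsheaves. Stable pairs have this property.

Conversely, the property implies that $H^0(I)$ is an ideal sheaf, that $H^1(I)$ is zero-dimensional, and that $\operatorname{Hom}(\mathcal O_y[-1],I)=0$ for all points $y$. Since $\operatorname{Ext}^2(H^1(I),\mathcal O)=0$, the inclusion $H^0(I)\to\mathcal O$ extends to $I$. Its cone is a pure one-dimensional sheaf, so $I$ is a stable pair. The framing keeps the support away from infinity. ∎

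Let $\mathcal N_\theta(u)$ be the stack of framed $\theta$-semistable objects of class $u$.

**Proposition 5.3.** *The stack $\mathcal N_\theta(u)$ has a separated good moduli space. Its closed points are the objects*
$$E_0\oplus\bigoplus_iV_i\otimes i_{x_i*}Q_i, \tag{5.3}$$
*where $E_0$ is framed and stable, the $Q_i$ are stable with $\theta(Q_i)=0$, and the pairs $(x_i,Q_i)$ are distinct with $x_i\neq\infty$.*

*Proof.* We use the following result of [AHH, Example 7.22 and Theorem 7.27]. Consider a noetherian heart of bounded amplitude that satisfies generic flatness. If the semistable locus for an additive function is open and of finite type, then it has a separated good moduli space, which parametrizes polystable objects.

An object $E$ lies in $\mathcal A_{\mathbb P^1}$ if and only if $\operatorname{pr}_*E(k-1)$, $\operatorname{pr}_*E(k)$ and $E_x$ lie in $\mathcal A$ for some $k$ and $x$. This is an open condition, so generic flatness holds. Any object of this heart whose fibres have class $[o]$ has rank one. Hence the result applies to (5.1), by Proposition 5.2(ii).

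The open condition $E_\infty\cong o$ holds for $E$ if and only if it holds for the associated polystable object. Indeed, it excludes torsion factors at infinity with $\theta=0$. It therefore defines a saturated open substack, and this substack is $\mathcal N_\theta(u)\times B\mathbb C^*$. ∎

### 5.4. The path

Choose $c_-$ small and $c_+$ large, both off the walls. We require that Proposition 5.2(i) and (iii) hold at these values, and that the wall of every class occurring in a decomposition of $(\beta,n)$ lies between them. Perturb $\theta_{c_-}$ and $\theta_{c_+}$ generically and join them by a segment. This segment meets the same walls, one at a time.

At a point $\theta$ of a wall, all $\sigma_\theta$-semistable objects with $\theta=0$ and $0<d\leq d_0$ have class a multiple of one primitive $v_0\in R$. So $\sigma_\theta$ is generic for these multiples. Write $\mathcal N(u)=\mathcal N_\theta(u)$. Write $\mathcal N^+(u)$ for the adjacent chamber on the side of stable pairs, and $\mathcal N^-(u)$ for the other.

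On the plus side, $\theta(v_0)$ has the sign of $\chi(v_0)$. So if $\chi(v_0)>0$, then $\mathcal N^+(u)\subset\mathcal N(u)$ consists of the objects with no non-zero torsion quotient with $\theta=0$, and $\mathcal N^-(u)$ of those with no such subobject. If $\chi(v_0)<0$, the two descriptions are exchanged.

We will need only the finitely many classes obtained from $(0,\beta,n)$ by subtracting classes of these walls. Twist all of them by one large $\mathcal O(k)$. By boundedness, each resulting $\mathcal N_\theta(u)$ on the path is a conical open substack of $\operatorname{Sing}\mathfrak P(u)$. From now on $u$ denotes one of these twisted classes.

## 6. The categorical wall-crossing formula

### 6.1. Crossing one wall

Fix a wall as in Subsection 5.4. Put $\sigma=\sigma_\theta$ and $\kappa=|\chi(v_0)|$.

**Theorem 6.1.** *There is a semiorthogonal decomposition*
$$\mathcal{DT}(\mathcal N^+(u))=\Big\langle\bigotimes_{i=1}^k\mathbb T_S^\sigma(j_iv_0)_{m_i+j_i^2v_0^2/2}\otimes\mathcal{DT}\Big(\mathcal N^-\big(u-\textstyle\sum_ij_iv_0\big)\Big)\Big\rangle,$$
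*indexed by $k\geq0$ and integers $j_i\geq1$, $m_i$ with $0\leq m_1/j_1<\dots<m_k/j_k<\kappa$.*

*Proof.* We assume $\chi(v_0)>0$ until the last step.

**Step 1. The slices.** Take a slice at the point (5.3), where $Q_i$ has class $j_iv_0$. Then $G=\prod GL(V_i)$. We apply (3.1) with $\mathcal T=R\operatorname{Hom}(F',F)[1]$. Since the Euler form is symmetric, $\operatorname{Hom}(V_i,V_{i'})$ and its dual occur in $V$ equally often. The multiplicity of $V_i$ exceeds that of $V_i^\vee$ by $-\chi(o,Q_i)=\kappa j_i$. So $V$ has the form studied in Section 4.

By (3.3), a point of the slice has a torsion quotient (resp. subobject) with $\theta=0$ exactly when it lies in an attracting locus of some $-1_I$ (resp. $1_I$). Hence $\mathcal N^\pm(u)$ corresponds to $V^\pm$. On each slice we take
$$\delta=-\tfrac12\mathcal E+\tfrac12\langle v_0,u\rangle\,\mathbf j.$$

**Step 2. Global windows.** A graded point of $\mathcal N(u)$ has its rank one part in weight zero. In the other weights it has torsion parts whose classes are multiples of $v_0$. Call these weights and classes its *type*. Condition (H) holds for each type, because the graded pieces of a semistable object are semistable when (5.1) vanishes on them. So each type has a Hall functor $\Phi$.

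By (2.1) and Proposition 3.1, $\Phi$ restricts on slices, up to shift, to the sum of the functors $\Psi_\lambda(-\otimes\ell_\lambda^{-1})$, where
$$\ell_\lambda=\mathcal E^{\lambda>0}+(V-\mathfrak g)^{\lambda<0}.$$
Self-duality and (3.1) give
$$(V_0-\mathfrak g)^{\lambda>0}=U^{\lambda<0}-(V-\mathfrak g)^{\lambda<0},\qquad (V-\mathfrak g)^{\lambda<0}=\mathcal T^{\lambda<0}+\mathcal E^{\lambda<0}-\mathcal E^{\lambda>0}.$$
It follows that
$$\delta+\tfrac12(V_0-\mathfrak g)^{\lambda>0}+\ell_\lambda=-\tfrac12\mathcal E^\lambda+\tfrac12\langle v_0,u\rangle\,\mathbf j+\tfrac12\mathcal T^{\lambda<0}+\tfrac12U^{\lambda<0}. \tag{6.1}$$
Pair this identity with $\lambda$. The term $\mathcal E^\lambda$ drops out, and Riemann–Roch computes the term involving $\mathcal T$. Thus $m_\lambda[a,b]+\langle\lambda,\ell_\lambda\rangle$ depends only on the type, and not on the slice. The same is true of $|\lambda|$.

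Let $\mathcal W_u[a,b]\subset\mathcal D(\mathcal N(u))$ consist of the objects $F$ such that, for every type, $\Phi^RF$ has no weights above $m_\lambda[a,b]+\langle\lambda,\ell_\lambda\rangle$. Let $\mathbb W_u[a,b]$ be its intersection with $\mathcal{DT}(\mathcal N(u))$. By Proposition 3.2(i) and (4.3), an object lies in these categories if and only if its restrictions lie in the local windows.

**Step 3. Globalizing the decompositions.** Consider one step of Proposition 4.2, and a compact object $F$ whose restrictions lie in the categories $\langle\Xi\rangle$. By Step 2, the local counits of Lemma 4.1 are the restrictions of a single global counit
$$\bigoplus\Phi\big((\Phi^RF)_m\big)\longrightarrow F.$$
The sum runs over finitely many types and weights. The following assertions can be checked on slices, and hold there by Lemma 4.1:

- The objects $(\Phi^RF)_m$ are compact and restrict into $\langle\Xi_\lambda\rangle\otimes\ell_\lambda$.
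- On objects with this property, the unit of the adjunction is an isomorphism in weight $m$, and their images under $\Phi$ restrict into $\langle\Xi\rangle$.
- The cone of the counit restricts into $\langle\Xi_0\rangle$, and such objects are killed by the functors $(\Phi^R-)_m$.

So each local step gives a global semiorthogonal decomposition.

Any compact object is brought into $\mathbb W_u[a,b]$ by finitely many such steps. The terms removed are left orthogonal to $\mathcal W_u[a,b]$. Hence $\mathbb W_u[a,b]$ generates $\mathcal W_u[a,b]$.

Choose a rational $a<0$ very close to zero. By Proposition 3.2(ii), the right adjoints of the restriction functors
$$\mathcal W_u[a,a+\kappa]\to\mathcal D(\mathcal N^+(u)),\qquad\mathcal W_u[a,a]\to\mathcal D(\mathcal N^-(u))$$
commute with restriction to slices. Their units and counits are isomorphisms on slices, by Proposition 4.3. Therefore
$$\mathbb W_u[a,a+\kappa]\simeq\mathcal{DT}(\mathcal N^+(u)),\qquad\mathbb W_u[a,a]\simeq\mathcal{DT}(\mathcal N^-(u)). \tag{6.2}$$

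**Step 4. The summands.** Consider step $j$ at level $b$ in Proposition 4.2(ii). The centre is
$$\mathcal Z=\operatorname{Sing}\mathfrak M_S^\sigma(jv_0)\times\mathcal N(u-jv_0).$$
Write $F=Q\oplus F_0$ accordingly. For $\lambda=1_I$ we have $U^{\lambda<0}=0$ and $\mathcal T^{\lambda<0}=R\operatorname{Hom}(Q,F_0)[1]$. The sum of the weights of the latter is
$$-\langle v_0,u-jv_0\rangle\,\mathbf j_I+jv_0^2\,\mathbf j_{I^c}.$$
So the right side of (6.1) equals
$$-\tfrac12\mathcal E^\lambda+\tfrac12jv_0^2\,\mathbf j_I+\big(\tfrac12\langle v_0,u-jv_0\rangle+jv_0^2\big)\mathbf j_{I^c}.$$
By (4.2), the summand is therefore defined on slices of $\mathcal Z$ by one window condition for each factor.

Apply (4.3) and the computation of Step 2 to the cocharacters of each factor, with $\kappa=0$ for the first. This expresses the two conditions as weight bounds on right adjoints of Hall functors in the separate factors, independently of the slice.

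The first condition defines the window of the tripled Ext-quiver with total weight $jb+j^2v_0^2/2$. This is the local definition of the quasi-BPS category in [PT2]. The second defines $\mathcal W_{u-jv_0}[a+jv_0^2,\,b+jv_0^2-0]$. Tensoring with $\det R\operatorname{Hom}(P,F_0)$, for a complex $P$ of class $jv_0$, removes the shift by $jv_0^2$.

Both windows are semiorthogonal components, so imposing both conditions gives their tensor product. We obtain
$$\mathbb W_u[a,b]=\Big\langle\mathbb W_u[a,b-0],\ \ \mathbb T^\sigma_S(jv_0)_{jb+j^2v_0^2/2}\otimes\mathbb W_{u-jv_0}[a,b-0]\ \ (j\geq1,\ jb\in\mathbb Z)\Big\rangle .$$
Since $j\leq d_0$, only finitely many levels $b\in(a,a+\kappa]$ contribute, and they lie in $[0,\kappa)$. Iterating this decomposition and using (6.2) proves the theorem when $\chi(v_0)>0$.

**Step 5. The case $\chi(v_0)<0$.** Take the $V_i$ of Section 4 to be the duals of the multiplicity spaces in (5.3). This exchanges subobjects and quotients, so $\mathcal N^\pm(u)$ again corresponds to $V^\pm$. In Step 4 we now have $\mathcal T^{\lambda<0}=R\operatorname{Hom}(F_0',Q)[1]$, so we replace $u$ by $u+[o]$ in the definition of $\delta$.

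Take $a$ slightly larger than $-\kappa$. The argument is otherwise unchanged, except that the scalar weights change sign. It gives the factors $\mathbb T^\sigma_S(jv_0)_{m-j^2v_0^2/2}$, where $m=-jb\in[0,j\kappa)$. Tensoring with a determinant line bundle changes the weight by $j^2v_0^2$, which gives the stated form. ∎

### 6.2. Proof of Theorem 1.1

The case $\beta=0$ is trivial. Otherwise, Proposition 5.2(iii) and Proposition 5.1 identify $\mathcal{PT}_X(\beta,n)$ with the DT category at the $c_+$ end of the path, for the twisted class. Apply Theorem 6.1 at each wall in turn.

By Proposition 5.2(i), the stack that remains at the $c_-$ end is empty unless the $(\beta,n)$-components of its class vanish. If they vanish, its only point is $o\boxtimes\mathcal O(k)$ for some $k\geq0$. By Proposition 5.1, its DT category is that of $\mathfrak P(0)=\operatorname{Spec}\mathbb C$.

Each wall contributes a finite set of pairs $(jv_0,m)$ with $0\leq m<|\chi(jv_0)|$ and distinct ratios $m/j$. Classes on different walls are not proportional. Every class of $R$ occurring in a decomposition of $(\beta,n)$ has its wall on the path. The summands are therefore indexed by exactly the sets in the statement. ∎
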